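\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Thm}{\textsc{Theorem}}[section]
\newtheorem{Prop}{\textsc{Proposition}}[section]
\newtheorem{Lem}{\textsc{Lemma}}[section]
\newtheorem{defi}{\textsc{Definition}}[section]
\theoremstyle{remark}
\newtheorem{rem}{\textsc{Remark}}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\V}{\mathcal V}
\newcommand{\ep}{\epsilon}

\begin{document}

\title[Blow-up with a supercritical gradient term]{Blow-up set and stable blow-up profiles for a heat equation with a supercritical nonlinear gradient term}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent\textbf{Abstract.}
We study the equation $\partial_tu=\Delta u+\mu|\nabla u|^q+u^p$, $\mu>0$, in the whole supercritical range $q>2p/(p+1)$. To our knowledge, its blow-up set and profile were known there only for $q=2$. We determine both for every nonconstant radially nonincreasing blow-up solution, in all dimensions and for all $p>1$. Blow-up occurs at one point if $q<p$, on a ball of explicit radius if $q=p$, and everywhere if $q>p$. A second critical exponent $q=2-1/p$ appears. Above it, the profile solves a Hamilton--Jacobi equation; below it, the profile has a new exponent which scaling does not predict. A finite-dimensional reduction and a degree argument show that these behaviors are stable under nonradial perturbations.

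\medskip\noindent\textbf{Ensemble d'explosion et profils stables pour une \'equation de la chaleur avec un terme en gradient surcritique.}
Pour tout $q>2p/(p+1)$, nous d\'eterminons l'ensemble d'explosion et le profil des solutions radiales d\'ecroissantes. Un second exposant critique $q=2-1/p$ s\'epare deux types de profils. Tous sont stables par perturbation non radiale.

\medskip\noindent\textbf{AMS Classification.} 35K55, 35B44, 35B35, 35F21.

\noindent\textbf{Keywords.} Nonlinear heat equation, gradient term, blow-up set, regional blow-up, blow-up profile, stability.

\section{Introduction and statement of the results}

This paper is about the nonnegative solutions of
\begin{equation}\label{eq}
\partial_tu=\Delta u+\mu|\nabla u|^q+u^p,\qquad u(\cdot,0)=u_0\in\mathcal X,
\end{equation}
where $x\in\R^N$, $N\ge1$, $\mathcal X$ is the cone of nonnegative functions in $W^{1,\infty}(\R^N)$, and
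\begin{equation}\label{hyp}
\mu>0,\qquad p>1,\qquad q>q_c\equiv\frac{2p}{p+1}.
\end{equation}
With $\mu<0$, this is the model of Chipot and Weissler \cite{CW}. How the gradient term changes the rate, the set and the profile of blow-up is the subject of Souplet's surveys \cite{S1,S2}; see also \cite{QS}.

\smallskip
Two simpler equations compete in \eqref{eq}:\\
- the \emph{semilinear heat equation} $\partial_tu=\Delta u+u^p$;\\
- the \emph{Hamilton--Jacobi equation} $\partial_tu=\mu|\nabla u|^q+u^p$.\\
Since $q\ne q_c$, the scaling of the first one changes $\mu$ into any positive number. Our statements and proofs are therefore written for $\mu=1$.

\smallskip
Problem \eqref{eq} is locally well posed in $\mathcal X$, and $u$ and $\nabla u$ are of class $C^{2,1}$ for $t>0$. By the maximum principle, $\nabla u$ stays bounded on any finite time interval on which $u$ is bounded. If the existence time $T$ is finite, the \emph{blow-up set} consists of the points near which $u$ is unbounded as $t\to T$.

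\smallskip
When $\mu=0$, the stable profile is a function of $|x|^2/((T-t)|\log(T-t)|)$; see Herrero and Vel\'azquez \cite{HV}, Bricmont and Kupiainen \cite{BK}, and Merle and Zaag \cite{MZ}. When $q<q_c$, Ebde and Zaag \cite{EZ} showed that this profile survives. Abdelhedi and Zaag \cite{AZ} later treated nonlocal gradient perturbations.

\smallskip
When $q=q_c$, $\mu>0$ and $p>3$, Tayachi and Zaag \cite{TZ1,TZ2} discovered that the neutral mode of the linearized equation is driven by the gradient term, and no longer by the quadratic term. They constructed a stable solution in which the logarithm is raised to the power $(p+1)/(p-1)$. A critical problem with an exponential source is treated in \cite{GNZ}.

\smallskip
When $q>q_c$ and $\mu>0$, the results we know of concern $q=2$. In that case $U=e^u-1$ solves $\partial_tU=\Delta U+(1+U)\log^p(1+U)$. Blow-up is single-point for $p>2$, regional for $p=2$ and global for $p<2$ (Lacey \cite{La}, Kawohl and Peletier \cite{KP}). Galaktionov and V\'azquez \cite{GV1,GV2} proved convergence to Hamilton--Jacobi profiles for classes of symmetric solutions. Le Balc'h and Souplet \cite{LS} recently studied such nonlinearities when they are localized in space. For $q\ne2$ the change of unknown is not available. Up to our knowledge, it has remained open whether a similar trichotomy holds, and no blow-up profile has been found.

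\smallskip
We answer both questions in the whole range \eqref{hyp}. Set
\begin{equation}\label{const}
\begin{gathered}
\alpha=\frac1{p-1},\qquad \kappa=\alpha^\alpha,\qquad q'=\frac q{q-1},\qquad q_*=2-\frac1p,\\
\gamma=\frac{p-q}{q(p-1)},\qquad k=\frac{2p}{p-1}-\frac{2-q}{q-1}.
\end{gathered}
\end{equation}
Then $q_c<q_*<p$, and \eqref{hyp} gives $\gamma<1/2$ and $k>2$.

\begin{Thm}[Blow-up profile and blow-up set]\label{th1}
Let $u_0\in\mathcal X$ be radial, nonincreasing in $|x|$ and not constant, and assume that $T<\infty$. Then the following holds with $a=0$.
\begin{itemize}
\item[(i)] If $q_c<q<q_*$, there is $b=b(N,p,q)>0$ such that
\[
u(x,t)\sim\big[(p-1)(T-t)+b|x-a|^k\big]^{-\frac1{p-1}}\quad\text{as }(x,t)\to(a,T).
\]
\item[(ii)] If $q=q_*$, then
\[
u(x,t)\sim\Bigg[(p-1)(T-t)+\frac{b\,|x-a|^{\frac{2p-1}{p-1}}}{\big|\log|x-a|\big|^{\frac p{p-1}}}\Bigg]^{-\frac1{p-1}}\quad\text{as }(x,t)\to(a,T),
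\]
where $b=\frac{(p-1)^2}{2p-1}\big(\frac{p(p-1)^2}{2p-1}\big)^{p/(p-1)}$.
\item[(iii)] If $q>q_*$, then
\begin{equation}\label{convF}
\sup_{x\in\R^N}\Big|(T-t)^\alpha u(x,t)-F\Big(\frac{|x-a|}{(T-t)^\gamma}\Big)\Big|\to0\quad\text{as }t\to T,
\end{equation}
where $F$ is the solution of $\alpha F+\gamma zF'=|F'|^q+F^p$ given by Lemma \ref{lemF}. If moreover $q<p$, then $F>0$, $F(z)\sim F_\infty z^{-q/(p-q)}$ at infinity with $F_\infty>0$, and
\begin{equation}\label{equivF}
u(x,t)\sim(T-t)^{-\alpha}F\big(|x-a|/(T-t)^\gamma\big)\quad\text{as }(x,t)\to(a,T).
\end{equation}
\item[(iv)] The blow-up set is $\{a\}$ if $q<p$, and $\R^N$ if $q>p$. If $q=p$, it is the closed ball with center $a$ and radius
\[
R_p=\frac{\pi}{(p-1)\sin(\pi/p)}.
\]
\end{itemize}
\end{Thm}

\begin{rem}
Large data do blow up, since $u$ is a supersolution of the semilinear heat equation. For $p=q=2$ we recover the radius $\pi$ of \cite{GV1}. For general $\mu$ the radius is $\mu^{1/p}R_p$.
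\end{rem}

\begin{rem}
Balancing $|\nabla u|^q$ with $u^p$ suggests the final singularity $|x|^{-q/(p-q)}$ whenever $q_c<q<p$. This exponent also governs the upper bounds of \cite{CFQ} for $\mu<0$. By (i), the guess is false below $q_*$: the true exponent $k/(p-1)$ is strictly larger.
\end{rem}

Symmetry and monotonicity can be removed near any of these solutions:

\begin{Thm}[Stability]\label{th2}
There is an open subset of $\mathcal X$, containing all the data of Theorem \ref{th1}, on which $T<\infty$ and (i)--(iv) hold for some $a\in\R^N$. On this set, $(a,T)$ depends continuously on $u_0$.
\end{Thm}

On the way we obtain the rate of every solution, with no symmetry assumption and no Sobolev restriction on $p$ (see \cite{ST} for earlier rate estimates with gradient terms).

\begin{Thm}[Blow-up rate]\label{th3}
Let $u_0\in\mathcal X$ and $T<\infty$. For $t$ close to $T$,
\[
\kappa\le(T-t)^\alpha\|u(t)\|_\infty\le\kappa+C(T-t)^{\frac12-\gamma},\qquad \|\nabla u(t)\|_\infty\le C(T-t)^{-\alpha-\gamma}.
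\]
\end{Thm}

\smallskip
Our starting point is the idea of \cite{TZ1,TZ2}: the action of the gradient term on the neutral mode fixes the size of the deviation from the flat solution, and hence the profile. As in \cite{BK,MZ,TZ1}, we trap the solution in a shrinking set, reduce its control to finitely many modes, and conclude by a topological argument. The supercritical range raises new difficulties:
\begin{itemize}
\item[-] The gradient term is as large as the linear terms. The neutral Hermite polynomial must be replaced by a non-explicit solution $\Psi$ of a nonlinear elliptic equation.
\item[-] The spectrum of the linearized operator is not explicit. We count its unstable modes by using the convexity of $\Psi$ and a Bochner argument borrowed from convex geometry \cite{CFM,Kl}.
\item[-] The gradient term also acts far outside the parabolic region, so that the solution does not simply follow the ODE $u'=u^p$ there. We use nonlinear barriers instead.
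\end{itemize}

\noindent We proceed as follows:\\
- Section 2 derives the exponents formally;\\
- Section 3 constructs the profiles, studies the linearized operator and proves Theorem \ref{th3};\\
- Section 4 proves Theorems \ref{th1} and \ref{th2}, assuming four propositions;\\
- Section 5 proves these propositions.

\section{A Formal Approach}

Only the notation and the exact equations of this section are used later. We put $\theta=p(q-1)/(p-1)$ and note that
\begin{equation}\label{ident}
q\gamma=q-\theta,\qquad k=2+q'(1-2\gamma)=q'+\frac{2(\theta-1)}{q-1}.
\end{equation}
In particular $q-q_*$, $\theta-1$ and $k-q'$ have the same sign. Given $(a,T)$, let
\[
\tau=T-t,\qquad y=\frac{x-a}{\sqrt\tau},\qquad s=-\log\tau,\qquad w=\tau^\alpha u,\qquad\lambda(s)=e^{-(\frac k2-1)s}.
\]
Equation \eqref{eq} becomes
\begin{equation}\label{eqw}
\partial_sw=\Delta w-\tfrac12y\cdot\nabla w-\alpha w+w^p+\lambda^{1-q}|\nabla w|^q.
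\end{equation}

\subsection{Inner expansion}
Following \cite{TZ1}, try $w-\kappa\approx w_2(s)(|y|^2-2N)$. Projecting \eqref{eqw} gives $w_2'\approx c\lambda^{1-q}|w_2|^q$ with $c>0$. For $q=q_c$ we have $\lambda=1$, and this is the law $|w_2|\approx Cs^{-1/(q-1)}$ of Tayachi and Zaag. For $q>q_c$ it gives $|w_2|\approx C\lambda$. We therefore write
\[
w=\kappa-\lambda\psi,
\]
and obtain the exact equation
\begin{equation}\label{eqpsi}
\mathcal N\psi:=\partial_s\psi-\Delta\psi+\tfrac12y\cdot\nabla\psi-\tfrac k2\psi+|\nabla\psi|^q=-B(\psi),
\end{equation}
where $B(\psi)=\lambda^{-1}\big[(\kappa-\lambda\psi)^p-\kappa^p+p\kappa^{p-1}\lambda\psi\big]$ satisfies
\begin{equation}\label{boundB}
0\le B(\psi)\le C\lambda\psi^2\quad\text{if }|\lambda\psi|\le\kappa.
\end{equation}
We expect $\psi$ to converge to a radial solution of
\begin{equation}\label{eqPsi}
\Delta\Psi-\tfrac12y\cdot\nabla\Psi+\tfrac k2\Psi=|\nabla\Psi|^q.
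\end{equation}

\subsection{Outer expansion}
For large $|y|$ we neglect diffusion. If the gradient term is negligible too, then $u^{1-p}-(p-1)\tau$ depends only on $x$. Otherwise we expect $w\approx F(z)$, where $z=|x-a|/\tau^\gamma$ and
\begin{equation}\label{eqF}
|F'|^q-\gamma zF'=f(F),\qquad f(F):=\alpha F-F^p.
\end{equation}
Note that $z^{q'}=\lambda|y|^{q'}$.

\subsection{Matching asymptotics}
If $k<q'$, the linear terms of \eqref{eqPsi} dominate at infinity, and $\Psi\approx b_0|y|^k$. Then $\lambda\Psi\approx b_0|x-a|^k/\tau$, which matches the first outer behavior. If $k>q'$, the gradient term limits the growth to $\Psi\approx c_*|y|^{q'}$, where
\[
c_*=\frac1{q'}\Big(\frac{\theta-1}q\Big)^{\frac1{q-1}}.
\]
This matches a solution of \eqref{eqF} with $\kappa-F\sim c_*z^{q'}$. The threshold $k=q'$ is exactly $q=q_*$.

\section{Formulation of the problem}

\subsection{The two profiles}

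\begin{Lem}[Inner profile]\label{lemPsi}
Equation \eqref{eqPsi} has a radial solution $\Psi(r)$, $r=|y|$, such that $\Psi(0)<0$ and $G=\Psi'$ satisfies $G'>0$ on $[0,\infty)$. The function $X=rG'/G$ is bounded and $X(0^+)=1$. As $r\to\infty$, we have $rG/\Psi\to\min(k,q')$ and
\[
\Psi(r)\sim\begin{cases}
b_0r^k\ \text{ for some }b_0>0&\text{if }\theta<1,\\
\frac1{q'}\,r^{q'}(q\log r^2)^{-\frac1{q-1}}&\text{if }\theta=1,\\
c_*r^{q'}&\text{if }\theta>1.
\end{cases}
\]
\end{Lem}

\begin{proof}
We solve the radial equation with $\Psi(0)=-c<0$ and $\Psi'(0)=0$, so that $G'(0)=kc/(2N)>0$. Differentiating gives
\begin{equation}\label{eqG}
\mathcal KG:=G''+\Big(\frac{N-1}r-\frac r2\Big)G'+\Big(\frac{k-1}2-\frac{N-1}{r^2}\Big)G=qG^{q-1}G'
\end{equation}
as long as $G>0$. With $Z=G^{q-1}/r$ and $D=(1+2qZ)X-(k-1)$, we get
\begin{equation}\label{XZ}
rX'=(1-X)(X+N-1)+\frac{r^2}2D,\qquad rZ'=\big((q-1)X-1\big)Z.
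\end{equation}

\emph{Step 1: Shooting.} Let $I_-$ be the set of $c>0$ for which $X$ vanishes somewhere. The first zero is simple. Indeed, if $X=X'=0$ there, differentiating \eqref{XZ} gives $X''<0$, whereas $X>0$ just before. Hence $I_-$ is open.

As $c\to0$, $\Psi/c$ converges to a solution of the linear equation. Its function $X$ solves the first equation of \eqref{XZ} with $Z=0$. Then $X'<0$ whenever $1\le X<k-1$, so $X<1$ for $r>0$. As long as $X>0$, we thus have $rX'\le N-(k-2)r^2/2$. So $X$ has a first zero, which is simple, and small values of $c$ belong to $I_-$.

Let $I_+$ be the set of $c$ for which, at some $r$ before any zero of $X$,
\begin{equation}\label{escape}
X>k\quad\text{and}\quad r^2+2qrG^{q-1}>2(k-1)(k+N-1).
\end{equation}
This set is open. Conditions \eqref{escape} persist for larger $r$, because the second one forces $X'>0$ at $X=k$. Hence $I_+\cap I_-=\emptyset$.

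As $c\to\infty$, the function $c^{-1/q}G(c^{-1/q'}\xi)$ converges to the solution of
\[
\tilde G'+\frac{N-1}\xi\tilde G=\frac k2+\tilde G^q,\qquad\tilde G(0)=0.
\]
This rescaling preserves $X$ and $rG^{q-1}$. In the limit,
\[
\xi X'=(1-X)(X+N-1)+q\xi\tilde G^{q-1}X,
\]
so $X>1$. At the end of the interval of existence, whether finite or not, $\xi\tilde G^{q-1}$ tends to infinity and $X$ is unbounded. So large values of $c$ belong to $I_+$.

By connectedness, some $c>0$ lies in neither set. For this $c$ we have $X>0$. The solution is global, since blow-up of $G$ would imply \eqref{escape}. Finally, $X\le k$ for large $r$.

\emph{Step 2: Behavior at infinity.} Since $X$ is bounded, \eqref{XZ} gives
\[
rD'=(1+2qZ)\big(\tfrac12r^2D+O(1)\big).
\]
If $r^2|D|$ exceeded a large constant at some point, $|D|$ would increase from there on, and $X$ would be unbounded by \eqref{XZ}. So $D=O(r^{-2})$. As $(q-1)(k-1)=2\theta-1$, we obtain
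\[
\frac{d\log Z}{d\log r}=\frac{2(\theta-1-qZ)}{1+2qZ}+O(r^{-2}).
\]
Therefore $Z\to(\theta-1)_+/q$ and $X\to\min(k,q')-1$. If $\theta<1$, then $Z$ decays like a power, so $r^{2(1-\theta)}Z$ has a positive limit. If $\theta=1$, then $Z=r^{o(1)}$ and $d(1/Z)/d\log r\to2q$. We conclude by integrating $G=(rZ)^{1/(q-1)}$.
\end{proof}

We fix this $\Psi$ and put $c_0=1-\Psi(0)$ and $W=\Psi+c_0\ge1$. Then $W$ has polynomial growth and
\begin{equation}\label{boundW}
(1+|y|)|\nabla W|+(1+|y|^2)|D^2W|+|y|+|\nabla W|^{q-1}\le CW.
\end{equation}

\begin{Lem}[Outer profile]\label{lemF}
Let $\theta>1$. Equation \eqref{eqF} has a solution $F$ on an interval $(0,z_*)$, with $F'<0$, $F(z_*^-)=0$, and $\kappa-F(z)\sim c_*z^{q'}$ as $z\to0$. For each $\ep>0$,
\begin{equation}\label{boundF}
z|F'|+z^2|F''|\le C_\ep|F'|^q\quad\text{where }F\ge\ep.
\end{equation}
If $q=p$, then $z_*=R_p$. If $q<p$, then $z_*=\infty$ and $z^{q/(p-q)}F\to F_\infty\in(0,\infty)$.
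\end{Lem}

We set $F(0)=\kappa$, and $F=0$ on $[z_*,\infty)$ when $z_*<\infty$.

\begin{proof}
For $z>0$ and $0<F<\kappa$, the equation $P^q+\gamma zP=f(F)$ has exactly one positive root $P(z,F)$, and this root is simple. We solve $F'=-P(z,F)$. Put $\zeta=z^{q'}$, $\kappa-F=\zeta c$ and $P=z^{q'-1}\varpi$. Since $f'(\kappa)=-1$, we get
\[
z\zeta'=q'\zeta,\qquad zc'=\varpi-q'c,\qquad \varpi^q+\gamma\varpi=f(\kappa-\zeta c)/\zeta=c+O(\zeta).
\]
In the variable $\log z$, this is a planar system for $(\zeta,c)$, smooth near $(0,c_*)$. This point is an equilibrium, at which $\varpi^{q-1}+\gamma=1/q'$. Its eigenvalues are $q'>0$ and $(q\varpi^{q-1}+\gamma)^{-1}-q'<0$. The unstable manifold gives $F$ near $0$, with $|F'|^{q-1}/z\to(\theta-1)/q$. Differentiating \eqref{eqF} gives
\[
\frac{zF''}{F'}=\frac{pF^{p-1}-\alpha-\gamma}{\gamma+q|F'|^{q-1}/z},
\]
which is bounded near $0$.

We continue $F$ as long as it is positive. It cannot have a positive limit, since this would give $|F'|\ge c/z$ for large $z$. Now \eqref{boundF} follows. If $q=p$, then $\gamma=0$, and the substitution $F=\kappa\sigma^\alpha$ gives
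\[
z_*=\int_0^\kappa f(F)^{-1/p}\,dF=\alpha\int_0^1\sigma^{\frac1p-1}(1-\sigma)^{-\frac1p}\,d\sigma=R_p.
\]
If $q<p$, then $\gamma>0$ and $\gamma z|F'|\le\alpha F$, so $z_*=\infty$. Moreover,
\[
\frac{d\log(z^{\alpha/\gamma}F)}{d\log z}=\frac{F^p+|F'|^q}{\gamma F}=O(F^{p-1}+z^{-q}).
\]
The right-hand side tends to $0$. So $F$ decays like a power, and the right-hand side is integrable in $\log z$. Finally, $\alpha/\gamma=q/(p-q)$.
\end{proof}

\subsection{The linearized operator}
The function $v=\psi-\Psi$ satisfies
\begin{equation}\label{eqv}
\partial_sv=\mathcal Lv-Q-B(\psi),
\end{equation}
where
\begin{gather*}
\mathcal L=\Delta-\nabla\mathcal U\cdot\nabla+\frac k2,\qquad \mathcal U(y)=\frac{|y|^2}4+q\int_0^{|y|}G^{q-1}\,dr,\\
Q=|\nabla\Psi+\nabla v|^q-|\nabla\Psi|^q-q|\nabla\Psi|^{q-2}\nabla\Psi\cdot\nabla v.
\end{gather*}
Let $\rho=e^{-\mathcal U}$, and let $\|\cdot\|$ be the norm of $L^2_\rho$. We have $\mathcal L1=k/2$, and differentiating \eqref{eqPsi} gives $\mathcal L\partial_i\Psi=\frac12\partial_i\Psi$. Put $\mathcal E=\operatorname{span}\{1,\partial_1\Psi,\dots,\partial_N\Psi\}$.

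\begin{Lem}[Spectral gap]\label{lemspec}
The operator $\mathcal L$ is self-adjoint in $L^2_\rho$, and $\mathcal L\le-\delta_0$ on $\mathcal E^\perp$ for some $\delta_0>0$.
\end{Lem}

\begin{proof}
The operator $\mathcal A=\frac k2-\mathcal L$ is associated with the form $\|\nabla\varphi\|^2$. Since $\mathcal U\in C^1$, cut-off and mollification show that $C_c^\infty$ is a core. As $y\cdot\nabla\mathcal U\ge|y|^2/2$, an integration by parts gives $\|y\varphi\|\le C(\|\varphi\|+\|\nabla\varphi\|)$. So the resolvent is compact. Let $\nu_1$ be the first positive eigenvalue of $\mathcal A$.

We have $\mathcal U\in W^{2,1}_{\rm loc}$, and $D^2\mathcal U>\frac12I$ away from the origin because $G,G'>0$. Bochner's identity on $C_c^\infty$ and Fatou's lemma give, on the domain of $\mathcal A$,
\[
\|\mathcal A\varphi\|^2\ge\|D^2\varphi\|^2+\int D^2\mathcal U(\nabla\varphi,\nabla\varphi)\,\rho.
\]
Suppose that $\varphi$ is not constant and $\int\nabla\varphi\,\rho=0$. The Poincar\'e inequality for each $\partial_i\varphi$ then yields
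\[
\|\mathcal A\varphi\|^2>(\nu_1+\tfrac12)\|\nabla\varphi\|^2=(\nu_1+\tfrac12)\langle\mathcal A\varphi,\varphi\rangle.
\]
So the map $\varphi\mapsto\int\nabla\varphi\,\rho$ is injective on the span $E$ of the eigenfunctions with eigenvalue in $(0,\nu_1+\frac12]$. In particular $\dim E\le N$.

Take an eigenfunction for $\nu_1$. The mean of one of its derivatives $\partial_i$ is not zero, so its odd part $\varphi$ with respect to $y_i$ is a nonzero eigenfunction. The function $\operatorname{sign}(y_i)|\varphi|$ has mean zero and the same Rayleigh quotient, so it is also an eigenfunction for $\nu_1$. It is not orthogonal to $\partial_i\Psi$. Hence $\nu_1=(k-1)/2$, and $E$ is spanned by the $\partial_i\Psi$. All the other positive eigenvalues of $\mathcal A$ thus exceed $k/2$.
\end{proof}

We write $v=v_++v_-$, with $v_+\in\mathcal E$ and $v_-\in\mathcal E^\perp$.

\subsection{Gradient estimates}
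The next estimate is of Bernstein type, in the spirit of \cite{GGK}.

\begin{Lem}\label{lemgrad}
Let $0<t_1<t_2$. Let $u$ solve \eqref{eq} and let $U'=U^p$ on $[t_1,t_2]$, with $U(t_1)\ge\|u(t_1)\|_\infty$. Then, at time $t_2$,
\[
|\nabla u|^q\le K\,\frac{U-u}{t_2-t_1},\qquad K=\frac{1+pq(t_2-t_1)U(t_2)^{p-1}}{q-1}.
\]
\end{Lem}

\begin{proof}
Let $\mathcal P=\partial_t-\Delta-q|\nabla u|^{q-2}\nabla u\cdot\nabla$. By comparison $u\le U$, so $\mathcal P(U-u)\ge(q-1)|\nabla u|^q$. Since $\mathcal P\partial_iu=pu^{p-1}\partial_iu$, convexity gives $\mathcal P|\nabla u|^q\le pqu^{p-1}|\nabla u|^q$ where $\nabla u\ne0$. The bounded function $(t-t_1)|\nabla u|^q-K(U-u)$ is therefore a subsolution of $\mathcal P$ where it is positive. It is nonpositive at $t_1$, and the maximum principle concludes.
\end{proof}

Assume that $\psi(\cdot,s-1)\ge-c_0$, with $s$ large. We can apply the lemma between the times $s-1$ and $s$, with $U(t_2)\le\tau^{-\alpha}(\kappa+C\lambda)$. Since $|\nabla u|^q=\tau^{-\alpha-1}\lambda|\nabla\psi|^q$, we get
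\begin{equation}\label{gradpsi}
|\nabla\psi(y,s)|^q\le C\big(1+|\psi(y,s)|\big).
\end{equation}
Here $T$ need not be the blow-up time.

\begin{proof}[Proof of Theorem \ref{th3}]
Let $M(t)=\|u(t)\|_\infty$. The lower bound follows by comparison with $U'=U^p$. We also recall Weissler's inequality \cite{We}:
\begin{equation}\label{weis}
e^{\sigma\Delta}u(t)\le\kappa\sigma^{-\alpha}\quad\text{for }0<\sigma\le T-t.
\end{equation}
It holds because, by Jensen's inequality, $t'\mapsto e^{(t+\sigma-t')\Delta}u(t')(x)$ is a supersolution of $U'=U^p$ on $[t,t+\sigma)$.

Suppose first that $t$ is close to $T$ and $M:=M(t)=\max_{[0,t]}M$. Lemma \ref{lemgrad} with $t_1=t-\frac\alpha2M^{1-p}$ and $U(t_1)=M$ gives $\|\nabla u(t)\|_\infty\le CM^{p/q}$. For $\sigma=\min(\tau,2\alpha M^{1-p})$, inequality \eqref{weis} gives
\[
\kappa\sigma^{-\alpha}\ge M-C\sqrt\sigma M^{p/q}=(1-o(1))M,
\]
since $p/q<(p+1)/2$. This forces $\sigma=\tau$, and so $M\le2\kappa\tau^{-\alpha}$. As $\tau^{-\alpha}$ increases with $t$, the same bound holds at all times close to $T$.

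Now Lemma \ref{lemgrad} with $t_1=t-2^{-p}\tau$ and $U(t_1)=2\kappa\tau^{-\alpha}$ gives
\[
\|\nabla u(t)\|_\infty\le C\tau^{-\alpha p/q}=C\tau^{-\alpha-\gamma}.
\]
Using \eqref{weis} with $\sigma=\tau$ completes the proof.
\end{proof}

\section{The proof without technical details}

\begin{defi}[A set shrinking to the profile]
For $0<\sigma\le1$, let $\V(\sigma)$ be the set of functions $\psi$ on $\R^N$ such that
\[
\frac W{1+\sigma W}\le\psi+c_0\le W+\sigma W^2.
\]
A solution $u$ is \emph{trapped at} $(a,T)$ if it is defined on $[0,T)$ and, for every $\sigma$, we have $\psi(s)\in\V(\sigma)$ for all large $s$.
\end{defi}

If $\psi\in\V(\sigma)$, then $\psi+c_0\ge\frac12$ and $|\psi-\Psi|\le\sigma W^2$. For a trapped solution, $\tau^\alpha u(a,t)\to\kappa$, so $T$ is the blow-up time. The point $a$ is unique: for large $s$, the set $\{w>\kappa\}$ contains $y=0$ and stays in a fixed ball of the variable $y$.

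Theorems \ref{th1} and \ref{th2} follow at once from the next three propositions.

\begin{Prop}[Radial solutions are trapped]\label{Prad}
The solutions of Theorem \ref{th1} are trapped at $(0,T)$.
\end{Prop}

\begin{Prop}[Profile of trapped solutions]\label{Pout}
A solution trapped at $(a,T)$ satisfies (i)--(iv) of Theorem \ref{th1}.
\end{Prop}

\begin{Prop}[Trapping is stable]\label{Pstab}
The set of $u_0\in\mathcal X$ whose solution is trapped is open, and $(a,T)$ is continuous on it.
\end{Prop}

The first two are proved in Section 5. For the third we use, as in \cite{MZ,TZ1}, the blow-up time and point as the parameters of the finite-dimensional problem.

Let $\hat u$ be trapped at $(\hat a,\hat T)$, and let $u$ be a nearby solution. For a small $\tau_0>0$ and $d=(d_0,d')\in\R\times\R^N$, put
\[
t_0=\hat T-\tau_0,\qquad T=\hat T+d_0\tau_0^{k/2},\qquad a=\hat a+d'\tau_0^{1/2},\qquad s_0=-\log(T-t_0).
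\]
We define $\psi$ and $v$ from $u$ and $(a,T)$. The map $J(d)=-\alpha\kappa d_0+d'\cdot\nabla\Psi$ is an isomorphism onto $\mathcal E$. For $\eta_0>0$, let
\[
\mathcal D=\{d:\|J(d)\|\le2\eta_0\},\qquad\eta(s)=\eta_0e^{-\delta(s-s_0)},\qquad\delta=\min\Big(\frac k8,\frac k2-1,\frac{\delta_0}2\Big).
\]

\begin{Prop}[Properties of the initial data]\label{Pinit}
There is $A_0\ge1$ with the following property. Let $\eta_0$ be small, then $\tau_0$ small, then $u_0$ close to $\hat u_0$. For all $d\in\mathcal D$,
\begin{equation}\label{init}
\lambda(s_0)\le\eta_0^2,\qquad\|v(s_0)-J(d)\|\le\frac{\eta_0}2,\qquad\psi(s)\in\V(A_0\eta_0)\ \text{ on }[s_0-2,s_0].
\end{equation}
\end{Prop}

\begin{Prop}[Reduction to finite dimension]\label{Pred}
There is $A\ge A_0$ such that the following holds for small $\eta_0$. Assume \eqref{init} and $\|v_+(s_0)\|\le\eta_0$. Then at least one of the following statements is true.
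\begin{itemize}
\item[(i)] For all $s\ge s_0$, $\psi(s)$ is defined and belongs to $\V(A\eta(s))$.
\item[(ii)] There is a first time $s_*\ge s_0$ at which $\|v_+\|=\eta$, and $\frac d{ds}(\|v_+\|/\eta)>0$ at $s_*$.
\end{itemize}
\end{Prop}

\begin{proof}[Proof of Proposition \ref{Pstab}]
Suppose that (i) fails for every $d\in\mathcal D$. Define $s_*(d)$ by (ii) if $\|v_+(s_0)\|\le\eta_0$, and put $s_*(d)=s_0$ otherwise. The crossing in (ii) is transverse, so $s_*$ is continuous. Hence
\[
d\mapsto v_+(s_*)/\|v_+(s_*)\|
\]
is a continuous map from $\mathcal D$ to the unit sphere of $\mathcal E$. On $\partial\mathcal D$, estimate \eqref{init} shows that $s_*=s_0$ and that this map is homotopic to $J/\|J\|$. The latter has degree $\pm1$, which is a contradiction.

So (i) holds for some $d\in\mathcal D$, and $u$ is trapped at the corresponding $(a,T)$. Continuity follows because $\tau_0$ can be taken arbitrarily small.
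\end{proof}

\section{Proof of the technical results}

\subsection{The initial data: proof of Proposition \ref{Pinit}}
Here $o(1)$ refers to $\tau_0\to0$, uniformly in $d\in\mathcal D$, $y\in\R^N$ and $s\in[s_0-2,s_0]$. The first condition in \eqref{init} is clear.

Take first $u=\hat u$. Put $\hat\tau=\hat T-t\in[\tau_0,8\tau_0]$, $\beta=\tau/\hat\tau=1+o(1)$, and $\hat y=\sqrt\beta\,y+(\tau_0/\hat\tau)^{1/2}d'$. By definition,
\[
\psi(y)=\beta^{1-k/2}\big[\beta^\alpha\hat\psi(\hat y)+\kappa(1-\beta^\alpha)\hat\tau^{1-k/2}\big].
\]
Therefore
\begin{equation}\label{shift}
\psi(y)+c_0=(1+o(1))\big(\hat\psi(\hat y)+c_0\big)-\alpha\kappa d_0(\tau_0/\hat\tau)^{k/2}+o(1).
\end{equation}
By continuous dependence on $[0,t_0]$, this remains true if $u_0$ is close enough to $\hat u_0$.

We have $\hat\psi\in\V(o(1))$ and $|d|\le C\eta_0$. Also $W(\hat y)=(1+O(\eta_0))W(y)$ by \eqref{boundW}. So \eqref{shift} gives
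\[
\psi+c_0\le(1+C\eta_0)\big(W+o(1)W^2\big),\qquad\frac1{\psi+c_0}\le(1+C\eta_0)\Big(\frac1W+o(1)\Big).
\]
Hence $\psi\in\V(A_0\eta_0)$, with $A_0$ depending only on $N,p,q$. At $s=s_0$ we have $\hat\tau=\tau_0$, and Taylor's formula gives $|v-J(d)|\le(C\eta_0^2+o(1))W^2$. This proves \eqref{init}. \qed

\subsection{The reduction: proof of Proposition \ref{Pred}}

\emph{Step 1: Barriers.} For a function $H(W,s)$, with primes denoting derivatives in $W$ and $H'\ge0$, equation \eqref{eqPsi} gives
\begin{multline*}
\mathcal N(H-c_0)=\partial_sH+\tfrac k2(WH'-H)+\tfrac k2c_0(1-H')\\
-H''|\nabla W|^2+\big((H')^q-H'\big)|\nabla W|^q.
\end{multline*}
Let $\sigma=A\eta(s)$, $H_+=W+\sigma W^2$ and $H_-=W/(1+\sigma W)$. We find
\begin{align*}
\mathcal N(H_+-c_0)&\ge\sigma\big[(\tfrac k2-\delta)W^2-kc_0W-2|\nabla W|^2\big],\\
\mathcal N(H_--c_0)&\le\sigma H_-^2\Big[\delta-\frac k2+\frac{kc_0}2\Big(\frac2W+\sigma\Big)+\frac{2|\nabla W|^2}{W^2}\Big].
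\end{align*}
By \eqref{boundW}, we can fix $R$, independent of $A$, such that for $|y|\ge R$ and $\sigma$ small the first expression is positive and the second is at most $-\frac k4\sigma H_-^2$.

Our choice of $\delta$ and \eqref{init} give $\lambda\le\eta_0\eta$ for $s\ge s_0$. Since $\frac12\le H_-\le1/\sigma$, estimate \eqref{boundB} yields $B(H_--c_0)\le C\eta_0\sigma H_-^2$. So, for small $\eta_0$, the functions $H_\pm-c_0$ are a supersolution and a subsolution of \eqref{eqpsi} in $|y|\ge R$. Moreover $|H_\pm-W|\ge\sigma/2$. By comparison,
\begin{equation}\label{keep}
\psi\in\V(A\eta)\ \text{ as long as }\ \sup_{|y|\le R}|v|\le A\eta/2.
\end{equation}

\emph{Step 2: Pointwise estimates.} Suppose that, on some interval $[s_0,s_1]$,
\begin{equation}\label{boot}
\psi\in\V(A\eta),\qquad\|v_+\|\le\eta,\qquad\|v_-\|\le\eta.
\end{equation}
This holds for $s_1=s_0$ by \eqref{init}. We take $A\eta_0\le1$; the constants $C$ below do not depend on $A$. By \eqref{gradpsi}, $|\nabla\psi|^q\le CW^2$ on $[s_0-1,s_1]$. On this interval we can therefore write
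\[
\partial_sv=\Delta v-\mathbf b\cdot\nabla v+\tfrac k2v-B(\psi),\qquad|\mathbf b|\le CW^2,\qquad0\le B(\psi)\le C\lambda W^4.
\]
The interior $L^2$--$L^\infty$ estimate gives, for $s\in[s_0,s_1]$,
\[
\sup_{|y|\le R}|v(s)|\le C\Big(\sup_{[s-1,s]}\|v\|+\lambda(s)\Big)\le C_1A_0\eta(s),
\]
with $C_1\ge1$. We fix $A=4C_1A_0$, so that the condition in \eqref{keep} holds with a margin. The interior gradient estimate on parabolic cylinders of radius $W(y)^{-2}$ gives $|\nabla v|\le CA\eta W^4$. Since every power of $W$ lies in $L^2_\rho$, it follows that
\[
\|Q+B(\psi)\|\le C(A\eta)^{\min(q,2)}+C\lambda=o(1)\eta\quad\text{as }\eta_0\to0.
\]

\emph{Step 3: The modes.} By \eqref{eqv} and Lemma \ref{lemspec},
\[
\frac d{ds}\|v_-\|\le-2\delta\|v_-\|+o(1)\eta,\qquad\frac d{ds}\|v_+\|\ge\frac12\|v_+\|-o(1)\eta.
\]
As $\|v_-(s_0)\|\le\eta_0/2$, the first inequality gives $\|v_-\|\le\frac34\eta$. The second shows that $\|v_+\|/\eta$ has a positive derivative whenever it equals $1$.

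Under \eqref{boot} we have $\psi\ge-c_0$, so $u$ cannot blow up at a finite value of $s$. Together with \eqref{keep}, the improved bounds show that \eqref{boot} extends beyond $s_1$ unless $\|v_+(s_1)\|=\eta(s_1)$. This proves the alternative. \qed

\subsection{Radial solutions: proof of Proposition \ref{Prad}}
The solution is radial. By the strong maximum principle for $\partial_1u$ in $\{x_1>0\}$, the function $g=\partial_r\psi$ is positive for $r=|y|>0$. It satisfies
\begin{equation}\label{eqg}
\partial_sg=\mathcal Kg-qg^{q-1}g'+Vg,\qquad V=p(w^{p-1}-\kappa^{p-1}).
\end{equation}
Let $\delta_1=\min(\frac14,\frac12-\gamma)$. Theorem \ref{th3} gives $0\le w(0,s)-\kappa\le Ce^{-\delta_1s}$ and $|\nabla w|\le Ce^{-\delta_1s}$. Hence
\begin{equation}\label{boundV}
V\le Ce^{-\delta_1s},\qquad|V|\le Ce^{-\delta_1s}(1+r).
\end{equation}
By \eqref{eqG}, the ratio $h=g/G$ solves an equation of logistic type:
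\begin{equation}\label{eqh}
\partial_sh=h''+\beta h'+qG^{q-2}G'\,(h-h^q)+Vh,\qquad\beta=\frac{N-1+2X}r-\frac r2-qg^{q-1}.
\end{equation}
Let $\ell(r)=r^2+r^{-1/2}$. Since $X$ is bounded and $X(0^+)=1$, we have
\begin{equation}\label{lyap}
\ell''+\beta\ell'\le-\ell/2\quad\text{for }r\notin[1/R,R],
\end{equation}
where $R$ depends only on a bound for $g$ on $(0,1]$. As $\ell$ tends to infinity at both ends of $(0,\infty)$, the maximum principle holds there for bounded functions, with no boundary condition.

\emph{Step 1: Upper bound.} On compact time intervals $g\le C\min(r,1)$, so $g$ and $h$ are bounded. Where $h>1$, we have $\partial_sh\le h''+\beta h'+Ce^{-\delta_1s}h$. Hence $h\le C$ for all large $s$. We can now fix $R$ in \eqref{lyap} independently of $s$.

\emph{Step 2: Lower bound.} We have
\[
\mathcal Kr^j=(j-1)(j+N-1)r^{j-2}+\tfrac12(k-1-j)r^j.
\]
So $\mathcal Kr=\frac{k-2}2r$ and $\mathcal K(r^{k+2}+r^{1/2})\le Cr$. For small $c>0$, the function $g_0=r-c(r^{k+2}+r^{1/2})$ is positive on $[1/R,R]$ and satisfies $\mathcal Kg_0\ge\frac{k-2}4r$.

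The set $\{r>0:g_0\ge0\}$ is compact in $(0,\infty)$. By \eqref{boundV} and because $q>1$, $\ep g_0$ is a strict subsolution of \eqref{eqg} on this set, for all small $\ep$ and all $s$ beyond some $s_1$. Choosing $\ep$ with $g>\ep g_0$ at time $s_1$, we get $g>\ep g_0$ afterwards. Thus
\[
0<\underline h:=\liminf_{s\to\infty}\min_{[1/R,R]}h\ \le\ \overline h:=\limsup_{s\to\infty}\max_{[1/R,R]}h<\infty.
\]

\emph{Step 3: Convergence of $h$.} Let $h_1<\min(1,\underline h)$ and $h_2>\max(1,\overline h)$. Note that $|Vh|\le Ce^{-\delta_1s}\ell$ and that $h-h^q$ has the sign of $1-h$. By \eqref{lyap} and comparison outside $[1/R,R]$, there is $K$ such that, for large $s$ and all $r>0$,
\begin{equation}\label{sandwich}
h_1-Ke^{-\delta_1s}\ell\le h\le h_2+Ke^{-\delta_1s}\ell.
\end{equation}
Suppose that $\overline h>1$. By parabolic regularity, suitable time translates of $h$ converge to a solution of \eqref{eqh} on $(0,\infty)\times\R$, with $V=0$, which takes the value $\overline h$. By \eqref{sandwich}, this value is its maximum. At the maximum point, \eqref{eqh} gives $\overline h-\overline h^{\,q}\ge0$, which is false. The case $0<\underline h<1$ is excluded in the same way.

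Now \eqref{sandwich} shows that $h\to1$ locally uniformly on $(0,\infty)$. Since $g\le CG$, we deduce that $\nabla v\to0$ locally uniformly on $\R^N$.

\emph{Step 4: Conclusion.} Take $\zeta\in C_c^\infty(\R^N)$ with integral $1$, and let $m(s)=\int v\zeta$. Then $v-m\to0$ locally uniformly. Since $\lambda\psi=\kappa-w\to0$ locally uniformly, \eqref{eqpsi} and \eqref{boundB} give
\[
m'=\tfrac k2m+o(1)(1+|m|),\qquad m=o\big(e^{(\frac k2-1)s}\big).
\]
If $m$ did not tend to $0$, the first relation would make it grow at least like $e^{(k-1)s/2}$, contradicting the second. So $\psi\to\Psi$ locally uniformly, and $g\le CG$ gives $\psi+c_0\le C_2W$ for some $C_2\ge2$.

Given $\sigma$, choose $r_1$ with $W(r_1)\ge C_2/\sigma$. For large $s$, the inequalities defining $\V(\sigma)$ hold for $r\le r_1$. For $r\ge r_1$, the monotonicity of $\psi$ gives $1/\sigma\le\psi+c_0\le\sigma W^2$. Hence $\psi(s)\in\V(\sigma)$. \qed

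\subsection{The outer region for $q\le q_*$}
We begin the proof of Proposition \ref{Pout}. Let $u$ be trapped at $(0,T)$. We use two consequences of the definition: $\psi\to\Psi$ locally uniformly, and, for each large $R$,
\begin{equation}\label{far}
\psi(y,s)\ge1\quad\text{for }|y|\ge R\text{ and }s\text{ large}.
\end{equation}

In this subsection $\theta\le1$ and $r=|x|$. Write $u=\kappa(\tau+\phi)^{-\alpha}$. Equation \eqref{eq} becomes
\begin{equation}\label{eqphi}
\mathcal Q\phi:=\partial_t\phi-\Delta\phi+\alpha p\frac{|\nabla\phi|^2}{\tau+\phi}+\kappa^{p(q-1)}\frac{|\nabla\phi|^q}{(\tau+\phi)^\theta}=0.
\end{equation}
Locally uniformly in $y$, we have
\begin{equation}\label{inphi}
\phi=\kappa^{-p}\tau^{k/2}\big(\Psi(y)+o(1)\big).
\end{equation}
Since $u\ge e^{t\Delta}u_0$, the function $\phi$ is bounded above for $r\le1$ and $t\ge T/2$.

\emph{Step 1: Approximate solutions.} Fix $0<\ep<\frac12\min(1,k-2)$. For a small $r_1>0$, let
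\[
\omega_+(r)=r^{k-\ep},\qquad\omega_-(r)=\big(r^{-k-\ep}+r_1^{-k-\ep}\big)^{-1}.
\]
With $P(Y)=Y^{-k}\Psi(Y)$, define
\[
\phi_\pm=(1\pm\ep)\kappa^{-p}r^kP(Y),\qquad Y=r/\sqrt\vartheta,\qquad\vartheta=\tau+\omega_\pm(r).
\]
We consider $\phi_+$ for $R\sqrt\tau\le r\le r_1$, and $\phi_-$ for $r\ge R\sqrt\tau$. In these regions $Y^{-2}\le R^{-2}+r_1^{k-2-\ep}$. In Steps 1--3, $o(1)$ refers to $R\to\infty$ and $r_1\to0$, uniformly in these regions.

By Lemma \ref{lemPsi}, $YP'/P=o(1)$ and $Y^2P''/P=O(1)$. Also $r|\omega_\pm'|+r^2|\omega_\pm''|\le C\omega_\pm$. Hence $r\partial_r\phi_\pm=(k+o(1))\phi_\pm$ and $r^2|\Delta\phi_\pm|\le C\phi_\pm$. Put
\[
E_\pm=(1\pm\ep)\kappa^{-p}\vartheta^{\frac k2-1}G(Y)^q.
\]
Since $YG^{q-1}\to\infty$, we have $\Psi/Y^2+|\Delta\Psi|=o(G^q)$. Using \eqref{eqPsi} and \eqref{ident}, we obtain
\begin{equation}\label{approx}
\begin{gathered}
\partial_t\phi_\pm=-(1+o(1))E_\pm,\qquad|\Delta\phi_\pm|+|\nabla\phi_\pm|^2/\phi_\pm=o(E_\pm),\\
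\kappa^{p(q-1)}\vartheta^{-\theta}|\nabla\phi_\pm|^q=\big((1\pm\ep)^{q-1}+o(1)\big)E_\pm.
\end{gathered}
\end{equation}
For large $Y$ and every $\iota>0$, we have $c_\iota Y^{-\iota}\le P(Y)\le C$. Since $Y^2\le r^2/\omega_\pm$, it follows for small $r_1$ that
\begin{equation}\label{omega}
\phi_+\le Cr^k\le\omega_+,\qquad\phi_-\ge c\min(r,r_1)^{k+\ep/2}\ge\omega_-.
\end{equation}

\emph{Step 2: Upper bound.} Let $j=k+1$ and $\chi=r^j-j(j+N-2)\tau r^{j-2}$. In our region,
\[
\partial_t\chi\ge\Delta\chi,\qquad\chi\ge r^j/2,\qquad\frac{r\partial_r\chi}\chi\ge j\ge\frac{r\partial_r\phi_+}{\phi_+}.
\]
For any $K\ge0$, the function $\bar\phi=\phi_++K\chi$ therefore satisfies
\[
\frac{\partial_r\bar\phi}{\partial_r\phi_+}\ge\frac{\bar\phi}{\phi_+}\ge\frac{\tau+\bar\phi}{\tau+\phi_+}\ge1.
\]
As $q>\theta$, the last term of \eqref{eqphi} is at least as large for $\bar\phi$ as for $\phi_+$. By \eqref{approx} and \eqref{omega},
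\[
\mathcal Q\bar\phi\ge\big((1+\ep)^{q-1}-1+o(1)\big)E_+>0.
\]
Fix $R$ and $r_1$. By \eqref{inphi}, there is $t_1$ such that $\phi\le\phi_+$ on $r=R\sqrt\tau$ for $t\ge t_1$. For large $K$ we also have $\phi\le\bar\phi$ at $t=t_1$ and on $r=r_1$. By comparison,
\begin{equation}\label{up}
\phi\le\phi_++Kr^{k+1}\quad\text{for }R\sqrt\tau\le r\le r_1,\ t\ge t_1.
\end{equation}

\emph{Step 3: Lower bound.} For $K>0$, let $H(\phi)=(\phi^{-\alpha}+K)^{-1/\alpha}$. Then
\[
H\le\min(\phi,K^{-1/\alpha}),\qquad H'=(H/\phi)^{\alpha p},\qquad H''=\alpha pH'\Big(\frac{H'}H-\frac1\phi\Big).
\]
Consequently
\[
-H''+\frac{\alpha p(H')^2}{\tau+H}\le\frac{\alpha pH'}\phi,\qquad(H')^{q-1}=\Big(\frac H\phi\Big)^\theta\le\Big(\frac{\tau+H}{\tau+\phi}\Big)^\theta.
\]
With \eqref{approx} and \eqref{omega}, this gives, uniformly in $K$,
\[
\mathcal Q\big(H(\phi_-)\big)\le H'(\phi_-)\big((1-\ep)^{q-1}-1+o(1)\big)E_-<0.
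\]
Fix $R$ and $r_1$. By \eqref{inphi} and \eqref{far}, there is $t_1$ such that $\phi\ge\phi_-$ on $r=R\sqrt\tau$ for $t\ge t_1$, and such that $\phi(\cdot,t_1)$ has a positive infimum outside that sphere. We take $K^{-1/\alpha}$ below this infimum. The corresponding supersolution of \eqref{eq} is bounded, together with its gradient, on compact time intervals. By comparison,
\begin{equation}\label{low}
\phi\ge H(\phi_-)\quad\text{for }r\ge R\sqrt\tau,\ t\ge t_1.
\end{equation}
Since $\phi_-\ge\omega_-$, the origin is the only blow-up point.

\emph{Step 4: Conclusion.} Let $\phi_*=\kappa^{-p}r^kP(r^{1-k/2})$, and let $(x,t)\to(0,T)$.

If $\tau\ge r^{k-\ep}$, then $\phi_*=o(\tau)$, and $\phi=o(\tau)$ by \eqref{inphi}, \eqref{up} and \eqref{low}. If $\tau\le r^{k-\ep}$, then \eqref{up} and \eqref{low} apply, and $\log Y^2=(k-2+O(\ep))|\log r|$ for both signs. Lemma \ref{lemPsi} then gives $\phi=(1+O(\ep)+o(1))\phi_*$.

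Since $\ep$ is arbitrary, $u\sim[(p-1)(\tau+\phi_*)]^{-\alpha}$. For $\theta<1$, this is (i) with $b=(p-1)\kappa^{-p}b_0$. For $\theta=1$, we have $k=q'=2+\alpha$ and $1/(q-1)=\alpha p$. So
\[
\phi_*\sim\kappa^{-p}k^{-1}r^k\big(q\alpha|\log r|\big)^{-\alpha p},
\]
which is (ii).

\subsection{The outer region for $q>q_*$}
We now regard $w$ as a function of $\mathbf z=x/\tau^\gamma$ and $s$, and write $z=|\mathbf z|$. It satisfies
\[
\mathcal Mw:=\partial_sw+\gamma\mathbf z\cdot\nabla w+f(w)-|\nabla w|^q-\frac{z^2}{|y|^2}\Delta w=0.
\]

\emph{Step 1: Proof of \eqref{convF}.} Let $\ep$ be so small that $f$ increases on $[0,2\ep]$. Consider $w_0=\chi(F(\xi))$, where $\xi=\Lambda(s)z$, $\chi$ is smooth and nondecreasing, and $|\Lambda'|\le\delta_2\Lambda$. By \eqref{eqF} and \eqref{boundF}, where $|y|\ge R$ and $F(\xi)\ge\ep$ we have
\begin{equation}\label{Mw}
\mathcal Mw_0=\big[f(\chi)-\chi'f(F)\big]+\chi'\big(1-\Lambda^q(\chi')^{q-1}\big)|F'|^q+O(\delta_2+R^{-2})|F'|^q.
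\end{equation}
The constant in the last term depends on $\ep$ and $\chi$, but not on $\Lambda$.

Since $z^{q'}=\lambda|y|^{q'}$, $\kappa-F\sim c_*z^{q'}$ and $\Psi\sim c_*|y|^{q'}$, for each large $R$ there is $s_1$ such that
\begin{equation}\label{bdry}
F\big((1+\ep)z\big)\le w\le F\big(z/(1+\ep)\big)\quad\text{for }|y|=R,\ s\ge s_1.
\end{equation}

For the lower bound, take $\Lambda=1+\ep+Ke^{-\delta_2s}$. Take $\chi$ concave on $[\ep,\kappa]$, with $\chi(\ep)=0$ and $\chi(F)=F$ for $F\ge2\ep$. Then $\chi\le F$ and $\chi'\ge1$. The bracket in \eqref{Mw} is nonpositive, and the next term is at most $-\ep|F'|^q$. So, for $\delta_2$ small and $R$ large, $w_0$ is a subsolution in $\{|y|\ge R,\ F(\xi)\ge\ep\}$, for every $K\ge0$. It lies below $w$ on the lateral boundary, by \eqref{bdry} and since $w\ge0$. For large $K$, the region is empty at $s=s_1$. By comparison,
\[
w\ge F(\Lambda z)-2\ep\quad\text{for }|y|\ge R,\ s\ge s_1.
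\]

For the upper bound, take $\Lambda=(1+\ep+Ke^{-\delta_2s})^{-1}$. Take $\chi$ convex, constant on $[0,\ep]$, with $\chi(F)=F$ for $F\ge2\ep$. Then $\chi\ge\max(F,\ep)$ and $0\le\chi'\le1$. The bracket in \eqref{Mw} is at least $(1-\chi')f(\ep)$, and the next term is at least $\frac\ep2\chi'|F'|^q$. Their sum is thus at least $c_\ep|F'|^q$. Where $F(\xi)\le\ep$, we have $\mathcal Mw_0=f(\chi(0))>0$. So $w_0$ is a supersolution in $|y|\ge R$, for $\delta_2$ small and $R$ large.

It remains to order the two functions at time $s_1$. By \eqref{far}, there are $t_0<T$ and $c>0$ such that
\[
\limsup_{|x|\to\infty}u(x,t)\le\kappa(T+c-t)^{-\alpha}
\]
at $t=t_0$. This inequality persists on $[t_0,T)$. Indeed, every limit of translates $u(x_n+\cdot,\cdot)$ with $|x_n|\to\infty$ solves \eqref{eq} and can be compared with the right-hand side. Increasing $s_1$, we thus have
\[
\limsup_{|y|\to\infty}w(s_1)<\ep\quad\text{and}\quad\sup_{|y|\ge R}w(s_1)<\kappa.
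\]
As $K\to\infty$, $w_0(s_1)$ tends to $\kappa$ locally uniformly and stays above $\ep$. So $w\le w_0$ at time $s_1$ for large $K$. By \eqref{bdry} and comparison,
\[
w\le F(\Lambda z)+2\ep\quad\text{for }|y|\ge R,\ s\ge s_1.
\]
For $|y|\le R$, both $w$ and $F(z)$ tend to $\kappa$. Letting $s\to\infty$ and then $\ep\to0$, we obtain \eqref{convF}.

\emph{Step 2: The blow-up set.} We need an analogue of the nondegeneracy theorem of Giga and Kohn \cite{GK}.

\begin{Lem}[No blow-up below a threshold]\label{lemnd}
Let $q\le p$ and $r_0>0$. There are $\ep_0,C>0$ such that the following holds for all $\nu,\tau_1\in(0,1]$. If
\[
\partial_tu=\nu\Delta u+|\nabla u|^q+u^p,\qquad0\le u\le\ep_0\tau^{-\alpha}\qquad\text{in }\overline B_{2r_0}\times[T-\tau_1,T),
\]
then $u\le C\tau_1^{-\alpha}$ in $\overline B_{r_0}\times[T-\tau_1,T)$.
\end{Lem}

\begin{proof}
Let $\zeta$ be smooth, with $0\le\zeta\le1$, $\zeta=0$ on $B_{r_0}$ and $\zeta=1$ on $\partial B_{2r_0}$. Take $j\ge\max(q',2+2\alpha)$ and
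\[
\bar u=\ep_0\big(\tau^{-\alpha}\zeta^j+\tau_1^{-\alpha}+L\tau_1^{-\alpha-1}(\tau_1-\tau)\big).
\]
Then $\partial_t\bar u=\ep_0(\alpha\tau^{-\alpha-1}\zeta^j+L\tau_1^{-\alpha-1})$. Distinguishing whether $\zeta^2/\tau$ is large or not, we get
\[
|\Delta\bar u|\le C\ep_0\tau^{-\alpha}\zeta^{j-2}\le\ep_0\big(\tfrac\alpha2\tau^{-\alpha-1}\zeta^j+C_3\big).
\]
Since $\alpha q\le\alpha p=\alpha+1$, we also have
\[
|\nabla\bar u|^q+\bar u^p\le C(\ep_0^q+\ep_0^p)\tau^{-\alpha-1}\zeta^j+C\ep_0^p(1+L)^p\tau_1^{-\alpha-1}.
\]
With $L=2C_3$ and $\ep_0$ small, $\bar u$ is a supersolution. It lies above $u$ on the parabolic boundary, so $u\le\bar u$.
\end{proof}

If $q>p$, then $\gamma<0$, and \eqref{convF} gives $\tau^\alpha u(x,t)\to\kappa$ for every $x$. If $q=p$, then $\tau^\alpha u\to F(|x|)$ uniformly. So every point of the ball $|x|\le R_p$ is a blow-up point, and by Lemma \ref{lemnd} there is no other. If $q<p$, then $\tau^\alpha u\to0$ uniformly away from the origin, and the same lemma gives single-point blow-up. This proves (iv).

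\emph{Step 3: Proof of \eqref{equivF}.} Let $q<p$ and $(x_n,t_n)\to(0,T)$. If $|x_n|/(T-t_n)^\gamma$ is bounded, the claim follows from \eqref{convF}, since $F>0$. We may thus assume that this ratio tends to infinity and that $x_n/|x_n|\to\bar x$. Put
\[
\sigma_n=|x_n|^{1/\gamma},\qquad u_n(x,t)=\sigma_n^\alpha u(\sigma_n^\gamma x,T+\sigma_nt),\qquad U(x,t)=|t|^{-\alpha}F(|x|/|t|^\gamma),
\]
for $-1\le t<0$. The function $u_n$ solves the equation of Lemma \ref{lemnd} with $\nu=\sigma_n^{1-2\gamma}\le1$, and $|u_n-U|\le o(1)|t|^{-\alpha}$. By Lemma \ref{lemF}, $U$ extends continuously to $t=0$ for $x\ne0$, with $U(\bar x,0)=F_\infty$. So Lemma \ref{lemnd} gives $u_n\le C$ on $\overline B_{1/4}(\bar x)\times[-\tau_1,0)$, for some $\tau_1>0$ and all large $n$.

Given $\ep>0$, choose $K\ge16(C+F_\infty)$ such that $|U-F_\infty|\le\ep+K|x-\bar x|^2$ in this ball for $t$ near $0$. We regard $u_n^p$ as a bounded source term. For large $L$, independent of $n$, the functions
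\[
F_\infty\pm\big(3\ep+K|x-\bar x|^2+Lt\big)
\]
are then a supersolution and a subsolution on $\overline B_{1/4}(\bar x)\times[-\ep/L,0)$. For large $n$, they enclose $u_n$ on the parabolic boundary, and hence everywhere. As $\ep$ is arbitrary, $u_n$ and $U$ both tend to $F_\infty$ along the points $(x_n/|x_n|,(t_n-T)/\sigma_n)$. This gives \eqref{equivF}, and completes the proof of Proposition \ref{Pout} and of Theorems \ref{th1} and \ref{th2}. \qed

\end{document}
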